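\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\mc}{\mathcal}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Ber}{\operatorname{Ber}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ang}[1]{\langle#1\rangle}
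\allowdisplaybreaks

\title[The sharp lower tail for dense random regular digraphs]{The sharp lower tail of the smallest singular value of dense random regular digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Draw $A$ uniformly from the adjacency matrices of $d$-regular digraphs on $n$ vertices, where $p=d/n$ is bounded away from $0$ and $1$. We prove that for each fixed $\eps>0$,
\[\PP\Big[s_n(A)\le t\sqrt{p(1-p)/n}\Big]=(1+o(1))\big(1-e^{-t-t^2/2}\big)\quad\text{uniformly in }t\ge\binom nd^{-1+\eps}.\]
It follows that $A$ is singular with probability $\binom nd^{-1+o(1)}$. This gives the asymptotically optimal value of both constants in a lower tail bound of Jain, Sah, and Sawhney.
\end{abstract}

\maketitle

\section{Introduction}
Write $\mc M_{n,d}$ for the collection of $n\times n$ zero/one matrices with exactly $d$ ones in every row and every column. These are the adjacency matrices of $d$-regular digraphs on $n$ labelled vertices, with loops permitted. Throughout, $A$ is a uniformly random member of $\mc M_{n,d}$, and
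\[p=d/n,\qquad \sigma=\sqrt{p(1-p)}.\]

We study the smallest singular value $s_n(A)=\min_{|x|=1}|Ax|$, where $|\cdot|$ is the Euclidean norm. Jain, Sah, and Sawhney \cite{JSS} proved that if $\min(d,n-d)\ge\lambda n$, then
\begin{equation}\label{eq:JSS}
\PP[s_n(A)\le\kappa]\le C_\lambda\kappa\sqrt n+2e^{-c_\lambda n}\qquad\text{for all }\kappa\ge0,
\end{equation}
with unspecified constants $C_\lambda,c_\lambda>0$. Our main result replaces this inequality by an asymptotic formula, valid down to the exponential scale at which equal rows appear. Let
\[\Psi(t)=1-e^{-t-t^2/2},\]
and note that $\Psi(t)\le t$, with $\Psi(t)/t\to1$ as $t\to0$.

\begin{theorem}\label{thm:main}
Fix $\lambda\in(0,1/2]$ and $\eps\in(0,1)$. As $n\to\infty$,
\[\PP\big[s_n(A)\le t\sigma/\sqrt n\big]=(1+o(1))\Psi(t),\]
uniformly over all $d$ with $\min(d,n-d)\ge\lambda n$ and all $t\ge\binom nd^{-1+\eps}$.
\end{theorem}

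\begin{corollary}\label{cor:main}
Fix $\lambda\in(0,1/2]$ and $\eps\in(0,1)$. If $n$ is sufficiently large and $\min(d,n-d)\ge\lambda n$, then
\[\PP[s_n(A)\le\kappa]\le\frac{1+\eps}{\sigma}\,\kappa\sqrt n+\binom nd^{-1+\eps}\qquad\text{for all }\kappa\ge0.\]
Moreover, $\PP[A\text{ is singular}]=\binom nd^{-1+o(1)}$ uniformly in this range of $d$.
\end{corollary}

\begin{remark}
The coefficient $1/\sigma$ is optimal by Theorem~\ref{thm:main}. The exponent $-1$ is optimal in both statements, because the first two rows of $A$ agree with probability $\Omega_\lambda\big(\binom nd^{-1}\big)$. For $d=\lfloor n/2\rfloor$ the singularity probability is $(1/2+o(1))^n$. For fixed $p<1/2$ it is $(p^p(1-p)^{1-p}+o(1))^n$, which is exponentially smaller than for a matrix of independent $\Ber(p)$ entries.
\end{remark}

\subsection{Background}
For matrices with independent entries, the lower tail is now well understood. Edelman \cite{Ede} showed that $\Psi$ is the limiting distribution function of $\sqrt n\,s_n$ in the Gaussian case, and Tao and Vu \cite{TV} proved that this limit is universal. Rudelson and Vershynin \cite{RV} obtained a bound of the form \eqref{eq:JSS} for subgaussian entries. Its two constants were sharpened separately. Tikhomirov \cite{Tik} found the exponential rate for sign matrices, and Hu, Song, and Wu \cite{HSW} recently found the exact asymptotics of their singularity probability. Sah, Sahasrabudhe, and Sawhney \cite{SSS} reduced the coefficient of the linear term to $1+o(1)$. For sign matrices, He and Cheng \cite{HC} and Gong \cite{Gong} obtained the coefficient $1$ conjectured by Spielman and Teng, and Gong's bound also has the optimal exponential rate. The rate is known as well for independent rows with exactly $n/2$ ones \cite{JSS2}.

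Much less precise information is available for $\mc M_{n,d}$. Invertibility with high probability for $3\le d\le n-3$ follows from work of Cook \cite{Cook}, Litvak et al.\ \cite{LLTTY17}, Huang \cite{Huang}, and M\'esz\'aros \cite{Mes}. Lower bounds on the smallest singular value, aimed at limiting spectral laws, appear in \cite{Cook2,LLTTY19,HH}. In the dense case, \eqref{eq:JSS} settled Cook's conjecture that singularity is exponentially unlikely. Since then, Liang, Yu, and Yu \cite{LYY} have bounded the probability of corank at least $k$ by $2e^{-c_\lambda nk}$, and Song, Wang, Yin, and Yu \cite{SWYY} have proved an exponential singularity bound for dense undirected regular graphs. These results do not identify the exponential rate. To our knowledge, \eqref{eq:JSS} was the best bound in the setting of Theorem~\ref{thm:main}, and the theorem is new even for fixed $t$.

\subsection{Overview of the proof}
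Any $n-1$ rows of $A$ determine the last one, so at least two rows must be resampled together. The proof of \eqref{eq:JSS} uses switchings between pairs of rows. However, two typical rows with a given sum can be chosen in only about $4^{\sigma^2n}$ ways. When $d=n/2$ this is $2^{n/2}$, and we need to see events of probability close to $2^{-n}$.

\smallskip\noindent\textbf{Resampling a block: }We resample a large constant number $K$ of rows. The other rows determine a kernel of dimension $K-1$, on which the block acts as a $(K-1)\times(K-1)$ matrix $X$. Following the sampling idea of Tao and Vu \cite{TV}, we compare $\sqrt n\,s_n(A)$ with $\sqrt K\,s_{K-1}(X)$. Although the column sums of the block are fixed, any $\ell$ independent zero-sum combinations of its rows retain almost the full entropy $\ell\log\binom nd$ (Lemma~\ref{lem:entropy}). This is what lets us reach the sharp rate.

\smallskip\noindent\textbf{Kernel vectors: }We need a local limit theorem for the image of a kernel vector under the block, at exponentially small scales. We use Tikhomirov's inversion of randomness \cite{Tik}, which first proves such a statement for a random vector. For that step we take moments of the high-frequency part of a Fourier integral. This method is due to Hu, Song, and Wu \cite{HSW}, and Gong \cite{Gong} gave a version with Gaussian coefficients. We need it for vector-valued sums, and for a large family of laws at once. To pass to kernel vectors without independent rows, we use a supermartingale in the model with independent columns (Proposition~\ref{prop:structure}).

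\smallskip\noindent\textbf{Relative errors: }All errors must be $o(t)$, where $t$ may be exponentially small. Thus we cannot discard the event that $\norm X$ is large. A similar difficulty is handled by negative correlation inequalities in \cite{CJMS,SSS}. Here we include exponential tilts in our family of laws, which gives the local limit theorem with weights. Integrating over the unit sphere of the kernel, as in the Kac--Rice formula, yields the lower tail of $s_{K-1}(X)$. A delocalization estimate then controls both the covariance of $X$ and the sampling error.

\subsection{Extensions}
Two natural strengthenings are not proved here. One is the exact asymptotics of the singularity probability, which we expect to have order $n^2\binom nd^{-1}$. A block of bounded size loses a small constant fraction of the entropy, so our argument does not see polynomial factors. The other is the range $d=o(n)$, where the block size would have to grow with $n$.

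\subsection{Notation}
The rows and columns of a matrix $M$ are $M_i$ and $M^{(j)}$, and $M_I$ is the submatrix formed by the rows in $I$. Its operator norm is $\norm M$ and its singular values are $s_1(M)\ge s_2(M)\ge\cdots$. The trace inner product is $\ang{\cdot,\cdot}$. We write $\one$ for the all-ones vector and also for indicators, $J$ for the all-ones matrix, and $x|_T$ for the restriction of $x$ to $T$. The zero-sum vectors in $\R^m$ form the space $\R_0^m$, with unit sphere $\Sp_0^{m-1}$. The \emph{weight} of a zero/one vector is its number of ones.

Let $h=h(p)=-p\log p-(1-p)\log(1-p)<1$. Then $\binom nd=e^{hn+O(\log n)}$, and a given vector of weight $d$ has probability exactly $e^{-hn}$ under $\Ber(p)^{\otimes n}$. From now on we fix $\lambda$ and $0<\eps<h(\lambda)/10$. We assume that $p\in[\lambda,1-\lambda]$ and that $n$ is large in terms of all fixed parameters. All estimates are uniform in $p$. Unless stated otherwise, the positive constants $C,c$ may depend on $\lambda$ and $\eps$, and further dependence is shown by subscripts.

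\subsection{Organization}
Section~\ref{sec:prelim} lists the results we quote and treats compressible vectors at the sharp rate. Section~\ref{sec:smooth} proves the Fourier estimates for kernel vectors. Theorem~\ref{thm:main} and Corollary~\ref{cor:main} are deduced in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prelim}
Both $A$ and $A^T$ preserve $\R_0^n$, and $\one$ is a singular vector for the largest singular value $d$. Hence $s_n(A)$ is the smallest singular value of the restriction of $A$ to $\R_0^n$.

\subsection{Spread vectors and standard estimates}
\begin{definition}[Spread and compressible vectors]
A vector $x\in\R^n$ is \emph{$\delta$-spread} if at least $\delta n$ coordinates of $\sqrt n\,x$ lie in $[\delta,1/\delta]$ and at least $\delta n$ lie in $[-1/\delta,-\delta]$. A unit vector is \emph{$\rho$-compressible} if it is within distance $\rho$ of a vector with at most $\rho n$ nonzero coordinates.
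\end{definition}

\begin{lemma}[{\cite[Corollary~2.3]{JSS}}]\label{lem:spread}
For each $\rho\in(0,1)$ there is $\delta\in(0,1)$ such that every vector in $\Sp_0^{n-1}$ is either $\rho$-compressible or $\delta$-spread.
\end{lemma}

By Markov's inequality, any vector within distance $\delta^2/4$ of a $\delta$-spread vector is $(\delta/2)$-spread.

The four parts of the next theorem are, in order, \cite[Theorem~3.1]{ACW}, a direct consequence of the combinatorial Berry--Esseen theorem \cite{Bol}, Kleitman's inequality \cite{Kle}, and the Kolmogorov--Rogozin inequality \cite{Rog}.

\begin{theorem}[Concentration and anti-concentration]\label{thm:tools}\leavevmode
\begin{enumerate}[(i)]
\item If $\xi$ is a uniformly random rearrangement of a vector in $[-1,1]^m$ and $f$ is convex and $1$-Lipschitz, then $\PP[|f(\xi)-\E f(\xi)|\ge u]\le2e^{-cu^2}$ for $u\ge0$, with $c$ absolute.
\item If $b\in\{0,1\}^m$ is uniform of weight $k$, where $\min(k,m-k)\ge\lambda m/2$, and $0\ne x\in\R_0^m$, then $\sup_u\PP[|b\cdot x-u|\le w]\le C(w+\norm x_\infty)/|x|$, with $C$ depending only on $\lambda$.
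\item If $f_1,\dots,f_m$ are Euclidean vectors of length greater than $2w$, then a uniformly random subset sum lies in a given ball of radius $w$ with probability at most $1/\sqrt m$.
\item If $\xi_1,\dots,\xi_k$ are independent real random variables with $\sup_u\PP[|\xi_l-u|\le a]\le1-a$ for some $a>0$, then $\PP[|\sum_l\xi_l|\le R]\le C_aR/\sqrt k$ for all $R\ge1$.
\end{enumerate}
\end{theorem}

Let $G$ be an $r\times r$ matrix of independent standard Gaussians, and put $\Psi_r(w)=\PP[s_r(G)\le w]$. By Edelman's formulas \cite[Section~3]{Ede}, the density of $s_r(G)$ is decreasing, its value at $0$ is $\sqrt2\,\Gamma(\frac{r+1}2)/\Gamma(\frac r2)\le\sqrt r$, and $\Psi_r(t/\sqrt r)\to\Psi(t)$ for each $t$. In particular, $\Psi_r$ is concave and $\sqrt r$-Lipschitz. The functions $\Psi_r(t/\sqrt r)/t$ are therefore decreasing with values in $[0,1]$, and their limit decreases continuously from $1$ to $0$. So the convergence is uniform:
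\begin{equation}\label{eq:edelman}
\lim_{r\to\infty}\ \sup_{t>0}\ \frac{|\Psi_r(t/\sqrt r)-\Psi(t)|}{t}=0.
\end{equation}

\subsection{Quasirandomness of regular digraphs}
As in \cite{JSS}, we compare $A$ with simpler models by asymptotic enumeration.

\begin{lemma}[Comparison with independent rows or columns]\label{lem:compare}
The following hold with constants depending only on $\lambda$.
\begin{enumerate}[(i)]
\item Any $m\le n/2$ given rows of $A$ take any given value with probability at most $Ce^m\binom nd^{-m}$.
\item $\PP[A_1=A_2]\ge c\binom nd^{-1}$.
\item A matrix with independent uniform columns of weight $d$ lies in $\mc M_{n,d}$ with probability at least $(c/\sqrt n)^n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $n/2\le\ell\le n$, and count the $\ell\times n$ zero/one matrices with row sums $d$ and column sums $t_1,\dots,t_n$, where $\sum_jt_j=\ell d$. If $|t_j-p\ell|\le2$ for all $j$, then by \cite[Theorem~1]{CGM} and Stirling's formula the count is
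\[\Theta(1)\binom nd^\ell\binom{\ell n}{\ell d}^{-1}\prod_{j}\binom\ell{t_j}=\Theta(1)\binom nd^\ell n\,(2\pi\sigma^2\ell)^{-n/2}.\]
Taking $\ell=n$ and $\ell=n-2$ gives (iii) and (ii).

For general column sums, the count does not decrease if a pair with $t_j\ge t_k+2$ is replaced by $(t_j-1,t_k+1)$. Indeed, given the other columns, the number of completions is $\binom a{(a+t_j-t_k)/2}$, where $a$ is the number of rows that lack exactly one $1$. So the count is largest when the $t_j$ differ by at most one. Now (i) follows by taking $\ell=n-m$, since $(n/\ell)^{n/2}\le e^m$.
\end{proof}

\begin{lemma}[Operator norm]\label{lem:norm}
There is an absolute constant $C_0$ with $\PP[\norm{A-pJ}>C_0\sqrt n]\le e^{-n}$.
\end{lemma}
\begin{proof}
Fix $x\in\Sp_0^{n-1}$ and a maximum matching $\pi$ of $[n]$. Condition on the sums $A_i+A_{i'}$ for $\{i,i'\}\in\pi$. The differences $A_i-A_{i'}$ are then independent, and each is a uniform zero-sum sign vector on its support. Theorem~\ref{thm:tools}(i) gives
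\[\E\exp\Big(c\sum_{\{i,i'\}\in\pi}((A_i-A_{i'})\cdot x)^2\Big)\le2^n\]
for an absolute $c>0$. A uniformly random $\pi$ contains each pair with probability at least $1/n$. Since $Ax\in\R_0^n$, the average of the sum over $\pi$ is at least $|Ax|^2$. By Jensen's inequality, $\E e^{c|Ax|^2}\le2^n$. Conclude by Markov's inequality and a $(1/2)$-net of $\Sp_0^{n-1}$ of size $5^n$.
\end{proof}

If $\norm{A-pJ}\le C_0\sqrt n$, then for every set $I$ of $m$ rows, the column sums $c_j$ of $A_I$ satisfy
\begin{equation}\label{eq:colsums}
\sum_{j=1}^n(c_j/m-p)^2\le C_0^2n/m.
\end{equation}
To see this, apply $(A-pJ)^T$ to the indicator vector of $I$. The same holds for $A^T$.

\subsection{Invertibility on compressible vectors}
\begin{lemma}[A single vector]\label{lem:single}
There is $c>0$ such that for all $x\in\Sp_0^{n-1}$ and $|I|\le\sqrt n$,
\[\PP\big[\norm{A-pJ}\le C_0\sqrt n,\ |A_{I^c}x|\le c\sqrt n\big]\le e^{-(h-\eps/2)n}.\]
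\end{lemma}
\begin{proof}
Choose $a$ small in terms of $\lambda$, then $\beta$ small in terms of $a$ and $\eps$, and let $c=a\beta/4$.

Suppose first that some $T\subseteq[n]$ satisfies
\[|T^c|\le(a\beta)^{-2},\qquad \big|x|_T\big|\ge\beta,\qquad\norm{x|_T}_\infty\le a\big|x|_T\big|.\]
The mean of $x|_T$ is $O_{a,\beta}(1/n)$. Let $b$ be uniform of weight $d$. Conditioning on $b|_{T^c}$ and centering $x|_T$, we get from Theorem~\ref{thm:tools}(ii) that $\PP[|b\cdot x|\le a\beta]\le Ca$, with $C$ depending only on $\lambda$. If $|A_{I^c}x|\le c\sqrt n$, then at least $n/4$ of the first $\lfloor n/2\rfloor$ rows satisfy $|A_i\cdot x|\le a\beta$. By Lemma~\ref{lem:compare}(i), this has probability at most $C(2e)^{n/2}(Ca)^{n/4}\le e^{-n}$.

If $\norm x_\infty\le a$, we can take $T=[n]$ above. Otherwise let $T=\{j:|x_j|\le a\beta\}$, which works unless $\big|x|_T\big|<\beta$. So we may assume that $\big|x|_T\big|<\beta$ and $|x_k|>a$ for some $k$. The event in the lemma then implies
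\[\Big|\sum_{j\notin T}x_j(A^{(j)}-p\one)|_{I^c}\Big|\le(C_0+1)\beta\sqrt n.\]
Given the other columns in this sum, any two values of $A^{(k)}$ satisfying the inequality differ in at most $4(C_0+1)^2\beta^2n/a^2+\sqrt n$ places. For small $\beta$ there are thus at most $e^{\eps n/4}$ such values. Applying Lemma~\ref{lem:compare}(i) to the boundedly many columns outside $T$ bounds the probability by $Ce^{\eps n/4}\binom nd^{-1}$.
\end{proof}

\begin{proposition}[Approximate kernel vectors are spread]\label{prop:E}
There is $\delta=\delta(\lambda,\eps)\in(0,1)$ such that the following event $\mc E$ has probability at least $1-e^{-(h-\eps)n}$:
\begin{enumerate}
\item[\textup{(E1)}] $\norm{A-pJ}\le C_0\sqrt n$;
\item[\textup{(E2)}] if $M\in\{A,A^T\}$, $|I|\le\sqrt n$, $x\in\Sp_0^{n-1}$ and $|M_{I^c}x|\le2$, then $x$ is $\delta$-spread.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $c$ be as in Lemma~\ref{lem:single}. For small $\rho$ we have $4\rho C_0\le c/2$, and the set of $\rho$-compressible vectors in $\Sp_0^{n-1}$ contains a $4\rho$-net of itself of size at most $\binom n{\lfloor\rho n\rfloor}(5/\rho)^{\rho n}\le e^{\eps n/4}$. Take a union bound in Lemma~\ref{lem:single} over this net, the $e^{o(n)}$ sets $I$, and the two choices of $M$. The claim now follows from Lemmas~\ref{lem:spread} and~\ref{lem:norm}.
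\end{proof}

\section{Rerandomization, entropy, and smooth vectors}\label{sec:smooth}
Fix $\delta$ from Proposition~\ref{prop:E}. Choose $\eta$ sufficiently small in terms of $\lambda,\eps,\delta$, and then an integer $K_0$ sufficiently large in terms of these. In particular, $\eta\le\delta/8$ and $K_0\ge C_0^2/\eta^3$. All of these parameters depend only on $\lambda$ and $\eps$. Let $K\ge K_0$ be any fixed integer. Let $w_1$ be the power of two in $[e^{-(h-2\eps)n},2e^{-(h-2\eps)n})$, and let
\[w_0=e^{-(h-3\eps)n}.\]

\subsection{Admissible laws}
We treat single rows and blocks of $K$ rows together.

\begin{definition}[Admissible laws]
Let $B$ be a random zero/one matrix with independent columns $b_1,\dots,b_n$. Its law $\nu$ is \emph{admissible} if there is a set of at least $(1-2\eta)n$ indices, called \emph{typical}, for which one of the following holds.
\begin{itemize}
\item (Row law.) $B$ has one row, and $|\E b_j-p|\le\eta$ for typical $j$.
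\item (Block law.) $B$ has $K$ rows, every $b_j$ has a deterministic weight $c_j$, and $\sum_jc_j=Kd$. For typical $j$, we have $|c_j/K-p|\le\eta$, and every vector of weight $c_j$ has probability between $e^{-\eta}\binom K{c_j}^{-1}$ and $e^{\eta}\binom K{c_j}^{-1}$.
\end{itemize}
\end{definition}

For a row law, put $r=1$ and $U=1$. For a block law, put $r=K-1$ and let $U$ be a fixed $K\times r$ matrix whose columns are an orthonormal basis of $\R_0^K$. Let $Z=U^TB$, with columns $z_j$, and let $\Omega$ be the event that every row of $B$ has weight $d$. For $x\in\R^n$ and $w>0$, define the smoothed density
\begin{equation}\label{eq:F}
F_\nu(x,w)=w^{-r}\,\E\big[\one_\Omega e^{-|Zx|^2/2w^2}\big]=(2\pi)^{-r/2}\int_{\R^r}e^{-w^2|\theta|^2/2}\,\E\big[\one_\Omega e^{i\theta\cdot Zx}\big]\,d\theta.
\end{equation}
Write $F_\nu=L_\nu+H_\nu$, where $L_\nu$ is the contribution of $|\theta|\le\delta\sqrt n/4$ and $H_\nu$ is the rest. Both parts are real.

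Let $B'$ consist of the first $r$ rows of $B$, with columns $b_j'$, and let $S=(B'\one-d\one)/\sqrt n$. Then $\Omega=\{S=0\}$, so
\begin{equation}\label{eq:Omega}
\one_\Omega=(2\pi\sqrt n)^{-r}\int_{[-\pi\sqrt n,\pi\sqrt n]^r}e^{i\phi\cdot S}\,d\phi.
\end{equation}
Given $\theta\in\R^r$, put $\hat\theta=\theta$ for a row law, and $\hat\theta_i=(U\theta)_i-(U\theta)_K$ for a block law. Then $\theta\cdot z_j-\hat\theta\cdot b_j'$ is deterministic, $|\hat\theta|\ge|\theta|$, and $\norm{\hat\theta}_\infty\le2|\theta|$. Moreover, for typical $j$ and each $i\le r$,
\begin{equation}\label{eq:twovalues}
b_j'\text{ takes two values differing by }e_i,\text{ each with probability at least }c_K.
\end{equation}
For a block law, this is seen by exchanging the entries in positions $i$ and $K$.

\begin{lemma}[Low frequencies]\label{lem:low}
Let $\nu$ be admissible and let $x$ be $(\delta/2)$-spread. For $|\theta|\le\delta\sqrt n/4$ and $\norm\phi_\infty\le\pi\sqrt n$,
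\[\big|\E e^{i(\theta\cdot Zx+\phi\cdot S)}\big|\le e^{-c_K(|\theta|^2+|\phi|^2)}.\]
Consequently $\nu(\Omega)\le C_Kn^{-r/2}$, and $|L_\nu(x,w)|\le C_Kn^{-r/2}$ for all $w>0$.
\end{lemma}
\begin{proof}
Let $a_j$ be the distance from $\phi/\sqrt n+x_j\hat\theta$ to $2\pi\mathbb Z^r$. By \eqref{eq:twovalues}, the left side is at most $\exp(-c_K\sum a_j^2)$, with the sum over typical $j$. There are at least $\delta n/4$ disjoint pairs $(j,k)$ of typical indices with $\sqrt n\,x_j,-\sqrt n\,x_k\in[\delta/2,2/\delta]$. For such a pair, $\norm{(x_j-x_k)\hat\theta}_\infty\le2<\pi$, and so
\[a_j+a_k\ge\delta|\theta|/\sqrt n,\qquad |\phi|/\sqrt n\le a_j+C_K|\theta|/\sqrt n.\]
Hence $a_j^2+a_k^2\ge c_K(|\theta|^2+|\phi|^2)/n$. Summing over the pairs gives the first claim, and \eqref{eq:Omega} gives the others.
\end{proof}

\subsection{The entropy of a block}
The next lemma says that each linear relation imposed on the rows of $Z$ costs almost as much as prescribing a row of $A$.

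\begin{lemma}[Cost of linear relations]\label{lem:entropy}
Let $\nu$ be admissible, let $1\le\ell\le r$, and let $\Theta$ be an $\ell\times r$ matrix with orthonormal rows. For all $u_1,\dots,u_n\in\R^\ell$,
\[\PP\big[\Omega,\ |\Theta z_j-u_j|\le1/n\text{ for all }j\big]\le e^{-\ell(h-\eps)n}.\]
\end{lemma}
\begin{proof}
Call this event $\mc A$. In this proof $C$ depends only on $\lambda$. Choose $\ell_0$ such that $\log(\ell+2)\le\eps\ell/2$ for $\ell\ge\ell_0$, and then $m$ large in terms of $\ell_0$ and $\lambda$. These depend only on $\lambda$ and $\eps$, so we may assume that $\eta m$ is as small as we wish and that $K>2m$.

We first claim that for every nonempty set $I$ of rows,
\begin{equation}\label{eq:density}
B_I\text{ has density at most }e^{C\eta|I|n}\text{ with respect to independent }\Ber(p)\text{ entries}.
\end{equation}
The columns that are not typical contribute at most $\lambda^{-2\eta|I|n}$. It suffices to show that a typical column contributes at most $e^{C\eta|I|}$, which is clear for row laws. For block laws, we may take the column to be uniform of weight $c_j$, at the cost of a factor $e^\eta$. If $|I|\le\eta K$, reveal its entries in $I$ one at a time. Each equals $1$ with conditional probability $p+O(\eta)$, which gives the bound. If $|I|>\eta K$, the density is at most
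\[\PP[\operatorname{Bin}(K,p)=c_j]^{-1}\le(K+1)e^{\eta^2K/\sigma^2}\le e^{C\eta|I|},\]
because $K\ge K_0$. This proves \eqref{eq:density}.

For a row law, $\mc A$ determines $B$, and \eqref{eq:density} finishes the proof. For a block law, let $f_1,\dots,f_K\in\R^\ell$ be the columns of $\Theta U^T$. Then
\[\Theta z_j=\sum_iB_{ij}f_i,\qquad\sum_if_i=0,\qquad\sum_if_if_i^T=\Id.\]
Call a pair $\{i,i'\}$ \emph{separated} if $|f_i-f_{i'}|>2/n$.

\smallskip\noindent\textbf{Case 1: $\ell\ge\ell_0$. }The matrix with columns $(f_i,K^{-1/2})$ has $\ell+1$ orthonormal rows. By the Cauchy--Binet formula, some set $I$ of $\ell+1$ columns has determinant at least $2^{-K/2}$ in absolute value, and hence smallest singular value at least $2^{-K/2}$. Condition on $B_{I^c}$. This fixes the column sums $a_j$ of $B_I$, so for large $n$ at most one value of $B_I$ lies in $\mc A$. Its conditional probability is at most $e^{C\eta(\ell+1)n}\prod_j\binom{\ell+1}{a_j}^{-1}$.

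Let $\beta$ be the mass function of $\operatorname{Bin}(\ell+1,p)$. On $\Omega$ we have $\sum_ja_j=(\ell+1)d$, and therefore
\[\prod_j\binom{\ell+1}{a_j}^{-1}=e^{-(\ell+1)hn}\prod_j\beta(a_j)^{-1}.\]
For independent $\Ber(p)$ entries, the last product has mean $(\ell+2)^n$. So \eqref{eq:density} gives
\[\PP[\mc A]\le e^{-(\ell+1)(h-C\eta)n}(\ell+2)^n\le e^{-\ell(h-\eps)n}.\]

\smallskip\noindent\textbf{Case 2: $\ell<\ell_0$ and there are $m$ disjoint separated pairs. }Consider a typical column, which we again take to be uniform at the cost of a factor $e^\eta$. Its $2m$ paired entries have density at most $2$ with respect to independent $\Ber(p)$ entries. By Chebyshev's inequality, at least $\sigma^2m$ of the pairs carry unequal entries, except with probability $C/m$. Given which pairs these are, and all other entries, their orientations are independent and uniform. Theorem~\ref{thm:tools}(iii) gives $\PP[|\Theta z_j-u_j|\le1/n]\le C/\sqrt m$. Hence $\PP[\mc A]\le(C/\sqrt m)^{n/2}\le e^{-\ell_0n}$.

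\smallskip\noindent\textbf{Case 3: $\ell<\ell_0$ and there are no $m$ disjoint separated pairs. }Let $I$ be the union of a maximal family of disjoint separated pairs. Then $|I|<2m$, and all $f_i$ with $i\notin I$ are within $2/n$ of one of them, say $f$. On $\mc A$,
\begin{equation}\label{eq:few}
\Big|\sum_{i\in I}B_{ij}(f_i-f)+c_jf-u_j\Big|\le3K/n\qquad\text{for all }j.
\end{equation}
We have $\sum_{i\le K}(f_i-f)(f_i-f)^T=\Id+Kff^T$, so the sum over $i\in I$ is at least $\Id/2$. By Cauchy--Binet, there is $I'\subseteq I$ of size $\ell$ such that $(f_i-f)_{i\in I'}$ has smallest singular value at least $c_K$. Thus \eqref{eq:few} and $B_{I\setminus I'}$ determine $B_{I'}$. On $\Omega$ its rows have weight $d$, so \eqref{eq:density} gives $\PP[\mc A]\le e^{2C\eta mn}e^{-\ell hn}$, which suffices.
\end{proof}

\begin{corollary}[A negative moment]\label{cor:det}
Let $\nu$ be admissible and $w\ge w_1$. Let $\Pi$ be the orthogonal projection onto $W^\perp$, where $W\subseteq\R^n$ is a subspace of dimension at most a constant $D$. Then
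\[\E\big[\one_\Omega\det(w^2\Id+Z\Pi Z^T)^{-(1+\eps)/2}\big]\le n^{C_{K,D}}.\]
\end{corollary}
\begin{proof}
Suppose that exactly $\ell$ of the $r$ singular values of $Z\Pi$ are at most $1/(2n)$. Then $\det(w^2\Id+Z\Pi Z^T)^{-1/2}\le(2n)^rw^{-\ell}$. If $\ell\ge1$, there is an $\ell\times r$ matrix $\Theta$ with orthonormal rows such that $\norm{\Theta Z-u}\le1/(2n)$, where $u=\Theta Z(\Id-\Pi)$. The rows of $u$ lie in $W$, and $\norm u\le\norm Z\le\sqrt{Kn}$. Such pairs $(\Theta,u)$ have an $n^{-2}$-net of size $n^{C_{K,D}}$, and some pair in the net satisfies $\norm{\Theta Z-u}\le1/n$. By Lemma~\ref{lem:entropy}, this happens together with $\Omega$ with probability at most $n^{C_{K,D}}e^{-\ell(h-\eps)n}$. Now sum over $\ell$, using $(1+\eps)(h-2\eps)\le h-\eps$.
\end{proof}

\subsection{High frequencies for Gaussian vectors}
Let $\gamma$ be the Gaussian measure $N(0,\Id/n)$ on $\R^n$, and let
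\[\mc B=\{x\in\R^n:|H_\nu(x,w)|>n^{-K}\text{ for some admissible }\nu\text{ and some }w\in[w_1,2]\}.\]

\begin{proposition}[Inversion of randomness]\label{prop:gauss}
We have $\gamma(\mc B)^{1/n}\to0$ as $n\to\infty$.
\end{proposition}
\begin{proof}
Fix the typical indices and, for a block law, the weights $c_j$. The law of each column then ranges over a polytope with at most $C_K$ vertices, and $H_\nu(x,w)$ is an affine function of each of these laws. So the maximum of $|H_\nu(x,w)|$ over $\nu$ is attained in a fixed family of at most $e^{C_Kn}$ laws. Also $|\partial_wH_\nu|\le C_Kw^{-r-1}$, so up to an error $n^{-K}/2$ we need only consider $e^{C_Kn}$ values of $w$. By Markov's inequality, it suffices to show that for each fixed $R\ge1$ there is an even constant $k$ with
\begin{equation}\label{eq:moment}
\int H_\nu(x,w)^k\,d\gamma(x)\le n^{C_{K,k}}e^{-\eps R^2n/8}
\end{equation}
for all admissible $\nu$ and $w\ge w_1$.

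\smallskip\noindent\textbf{Expanding the moment: }Stack independent copies $Z_1,\dots,Z_k$ of $Z$ into an $rk\times n$ matrix $\bZ$ with columns $\bz_j$. Let $\Omega'$ be the event that every copy satisfies $\Omega$. Writing $\theta=(\theta_1,\dots,\theta_k)\in(\R^r)^k$, put
\[\Delta=\inf\{|\bZ^T\theta|:|\theta_l|>\delta/4\text{ for all }l\}.\]
Expand the power, integrate in $x$, and rescale $\theta$ by $\sqrt n$. The left side of \eqref{eq:moment} is at most
\[n^{rk/2}\,\E\Big[\one_{\Omega'}\int_{\min_l|\theta_l|>\delta/4}e^{-(w^2|\theta|^2+|\bZ^T\theta|^2)/2}\,d\theta\Big]\le n^{C_{K,k}}\,\E\big[\one_{\Omega'}e^{-\Delta^2/4}\det(w^2\Id+\bZ\bZ^T)^{-1/2}\big].\]
Let $\Pi_l$ project onto the orthogonal complement of the rows of $Z_1,\dots,Z_{l-1}$. Orthogonalizing the rows of $(\bZ,w\Id)$ block by block gives
\[\det(w^2\Id+\bZ\bZ^T)\ge\prod_{l=1}^k\det(w^2\Id+Z_l\Pi_lZ_l^T).\]
By H\"older's inequality and $k$ applications of Corollary~\ref{cor:det}, the moment is at most $n^{C_{K,k}}(\E e^{-\Delta^2/4})^{\eps/(1+\eps)}$. So \eqref{eq:moment} will follow if $\PP[\Delta<R\sqrt n]\le e^{-R^2n}$.

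\smallskip\noindent\textbf{Relations involving every copy: }Suppose that $\Delta<R\sqrt n$. Then there are a set $T$ of at least $n/2$ typical indices and vectors $f_1,\dots,f_k\in\{\pm e_1,\dots,\pm e_r\}$ such that the polyhedron
\[\{\theta:f_l\cdot\theta_l\ge\delta/(4\sqrt r)\text{ for all }l,\quad|\theta\cdot\bz_j|\le2R\text{ for all }j\in T\}\]
is nonempty. Let $\theta^*$ be its point of least norm. This point is characterized by being a nonnegative combination of the inward normals of the constraints that are tight at it. By Carath\'eodory's theorem, $rk$ normals suffice. Hence there is $T_0\subseteq T$ with $|T_0|\le rk$ such that $\theta^*$ is still the point of least norm when $T$ is replaced by $T_0$.

Fix $T$, $T_0$ and the $f_l$, in at most $3^n(2r)^k$ ways, and condition on the columns in $T_0$. This determines $\theta^*$. For $j\in T\setminus T_0$, the variable $\theta^*\cdot\bz_j$ is a sum of $k$ independent terms. By \eqref{eq:twovalues}, each term takes two values at distance at least $c_K$, with probability at least $c_K$ each. Theorem~\ref{thm:tools}(iv) and the independence of the columns give
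\[\PP[\Delta<R\sqrt n]\le3^n(2r)^k(C_KR/\sqrt k)^{n/3}\le e^{-R^2n}\]
for $k$ large in terms of $K$ and $R$.
\end{proof}

\subsection{Kernel vectors are smooth}
\begin{definition}[Smooth vectors]
A unit vector $x$ is \emph{smooth} if it is $\delta$-spread and $|H_\nu(x,w)|\le2n^{-K}$ for all block laws $\nu$ and all $w\in[w_0,1]$.
\end{definition}

\begin{proposition}\label{prop:structure}
Fix a set $I$ of $K$ rows. With probability at least $1-e^{-n}$, either \textup{(E1)} fails or every $\delta$-spread unit vector $x$ with $|A_{I^c}x|\le w_1$ is smooth.
\end{proposition}
\begin{proof}
By symmetry, assume that $I$ consists of the last $K$ rows.

\smallskip\noindent\textbf{A supermartingale: }For an $n\times n$ zero/one matrix $M$ with column sums $d$, let $\nu_i$ be the product of the Bernoulli laws with means $(d-\sum_{k<i}M_{kj})/(n-i+1)$, $j\in[n]$. Define
\[W_w(M,y)=\prod_{i=1}^{n-K}\frac{\one[M_i\text{ has weight }d]\,e^{-(M_i\cdot y)^2/2w^2}}{wF_{\nu_i}(y,w)},\]
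where $F_{\nu_i}$ is given by \eqref{eq:F} and $0/0=0$. If $M$ has independent uniform columns of weight $d$, then $\nu_i$ is the law of $M_i$ given the earlier rows. Each factor then has conditional mean at most $1$, so $\E W_w(M,y)\le1$. Lemma~\ref{lem:compare}(iii) gives $\E W_w(A,y)\le(C\sqrt n)^n$. By Markov's inequality and Proposition~\ref{prop:gauss}, with probability at least $1-e^{-n}$ we have
\begin{equation}\label{eq:W}
\int_{\mc B}W_w(A,y)\,d\gamma(y)\le e^{2n}(C\sqrt n)^n\gamma(\mc B)=(o(1)\sqrt n)^n
\end{equation}
for all powers of two $w\in[w_1,1]$.

Fix $A$ satisfying \eqref{eq:W} and (E1). By \eqref{eq:colsums}, its laws $\nu_1,\dots,\nu_{n-K}$ are admissible row laws. Fix $x$ as in the statement and let $g\sim\gamma$. For a power of two $w$, consider the assertions
\[(\mathrm U_w):\ F_\nu(x,w)\le C_*/\sqrt n\text{ for all row laws }\nu,\qquad\quad(\mathrm G_w):\ \PP_g[x+wg\in\mc B]\le1/2.\]
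Here $C_*$ is a large constant depending on $K$. Since $F_\nu(x,w)\le\nu(\Omega)/w$ for row laws, $(\mathrm U_w)$ holds for $w\ge\delta^2/16$. We now descend through the scales.

\smallskip\noindent\textbf{$(\mathrm U_{2w})$ implies $(\mathrm G_w)$ for $w_1\le w\le1$: }Put $y=x+wg$. If $b$ has weight $d$, then $b\cdot g\sim N(0,p)$. Therefore
\[\E_gF_{\nu_i}(y,w)=F_{\nu_i}(x,w\sqrt{1+p})\le2F_{\nu_i}(x,2w)\le2C_*/\sqrt n.\]
Also $\E_g|A_{I^c}y|^2\le nw^2$ and $\E|g|^2=1$. Suppose that $(\mathrm G_w)$ fails. By Markov's inequality, with probability at least $1/4$ we then have
\[y\in\mc B,\qquad\frac1{n-K}\sum_iF_{\nu_i}(y,w)\le\frac{32C_*}{\sqrt n},\qquad|A_{I^c}y|^2\le16nw^2,\qquad|y|\le5.\]
For such $y$, the AM--GM inequality gives $W_w(A,y)\ge e^{-8n}(\sqrt n/(32C_*w))^{n-K}$. On the ball of radius $5$, the law of $y$ has density at most $w^{-n}e^{13n}$ with respect to $\gamma$. Hence
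\[\int_{\mc B}W_w(A,y)\,d\gamma(y)\ge\frac14e^{-21n}w^K\Big(\frac{\sqrt n}{32C_*}\Big)^{n-K}\ge(c_K\sqrt n)^n,\]
where we used $w\ge e^{-n}$. This contradicts \eqref{eq:W}.

\smallskip\noindent\textbf{$(\mathrm G_w)$ implies $(\mathrm U_w)$ for $w_1\le w<\delta^2/16$: }Fix a row law $\nu$ with $\nu(\Omega)>0$. Let $\mu$ be the probability measure on vectors of weight $d$ proportional to $\nu(b)e^{-(b\cdot x)^2/2w^2}$. By $(\mathrm G_w)$ and Markov's inequality, there is $g$ with
\[y=x+wg\notin\mc B,\qquad|g|\le4,\qquad\sum_b\mu(b)(b\cdot g)^2\le4.\]
The vector $y$ is $(\delta/2)$-spread and lies outside $\mc B$, so $F_\nu(y,2w)\le C_K/\sqrt n$ by Lemma~\ref{lem:low}. On the other hand, $(b\cdot y)^2\le2(b\cdot x)^2+2w^2(b\cdot g)^2$, and Jensen's inequality gives
\[F_\nu(y,2w)\ge\frac12F_\nu(x,w)\sum_b\mu(b)e^{-(b\cdot g)^2/4}\ge\frac1{2e}F_\nu(x,w).\]
The constant $C_K$ here does not depend on $C_*$, so $(\mathrm U_w)$ holds if $C_*$ was chosen large enough.

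\smallskip\noindent\textbf{The smallest scale: }By induction, $(\mathrm G_{w_1})$ holds. So there is $y\notin\mc B$ with $|x-y|\le4w_1$. Let $\nu$ be a block law and $w\in[w_0,1]$. Then $|Z(x-y)|\le e^{-\eps n/2}w$ always. For vectors $a,b$ with $|b|\le1$ we have $|e^{-|a+b|^2/2}-e^{-|a|^2/2}|\le C|b|e^{-|a|^2/8}$. Thus
\[|F_\nu(x,w)-F_\nu(y,w)|\le C_Ke^{-\eps n/2}F_\nu(y,2w)\le C_Ke^{-\eps n/2}.\]
Directly from the definition, $|L_\nu(x,w)-L_\nu(y,w)|\le n^{C_K}w_1$. Since $|H_\nu(y,w)|\le n^{-K}$, it follows that $|H_\nu(x,w)|\le2n^{-K}$.
\end{proof}

\section{Singular value asymptotics -- Proof of Theorem~\ref{thm:main}}\label{sec:proof}
\subsection{Initial reduction}
Fix $\tau\in(0,e^{-n^2})$ such that $\widetilde A=A+\tau\Id$ is invertible for every $A\in\mc M_{n,d}$. Let $N$ be the matrix which acts as $\widetilde A^{-1}$ on $\R_0^n$ and satisfies $N\one=0$. Then $N$ and $N^T$ have the same law.

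From now on $r=K-1$. For a set $I$ of $K$ rows, let $U_I$ be the $n\times r$ matrix which equals $U$ on the rows in $I$ and vanishes elsewhere. The space
\[V_I=\{x\in\R_0^n:\widetilde A_{I^c}x=0\}\]
is the range of $NU_I$. It has dimension $r$ and is determined by $A_{I^c}$. Choose, as a function of $A_{I^c}$, an $n\times r$ matrix $Y$ whose columns are an orthonormal basis of $V_I$. Its rows $y_1,\dots,y_n\in\R^r$ satisfy $\sum_jy_j=0$ and $\sum_jy_jy_j^T=\Id$. Define the \emph{reduced matrix}
\[X_I=U^TA_IY.\]
Since $\widetilde A$ maps $V_I$ onto the range of $U_I$, with inverse $N$, we have
\begin{equation}\label{eq:inverse}
\big|s_n(A)-\norm N^{-1}\big|\le\tau,\qquad\big|s_r(X_I)-\norm{NU_I}^{-1}\big|\le\tau.
\end{equation}

Let $c_j$ be the column sums of $A_I$. Let $\mc G_I$ be the event that they satisfy \eqref{eq:colsums} and that every unit vector in $V_I$ is smooth. This event is determined by $A_{I^c}$. By Propositions~\ref{prop:E} and~\ref{prop:structure},
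\begin{equation}\label{eq:good}
\PP[\mc E^c]+\PP[\mc G_I^c]\le w_0.
\end{equation}
Finally, define numbers $v_j$ and a symmetric $r\times r$ matrix $Q$ by
\[v_j=\frac{c_j(K-c_j)}{K(K-1)},\qquad u^TQu=\min_{a\in\R}\sum_jv_j(y_j\cdot u-a)^2.\]

\subsection{The reduced matrix}
\begin{proposition}[Conditional lower tail]\label{prop:block}
Fix $K\ge K_0$, and condition on any value of $A_{I^c}$ for which $\mc G_I$ holds.
\begin{enumerate}[(a)]
\item For all $w\ge w_0$, we have $\PP[s_r(X_I)\le w]\le C_Kw$.
\item Fix $0<\alpha\le\beta$. If $\max_j|y_j|\le n^{-1/8}$ and $\alpha^2\sigma^2\Id\preceq Q\preceq\beta^2\sigma^2\Id$, then for all $w\ge nw_0$,
\[(1-o(1))\Psi_r\Big(\frac w{\beta\sigma}\Big)\le\PP[s_r(X_I)\le w]\le(1+o(1))\Psi_r\Big(\frac w{\alpha\sigma}\Big).\]
The error terms are uniform in $w$ and in the conditioning.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $B$ have independent uniform columns of weights $c_j$. Denote its law by $\nu_0$ and expectation under it by $\E_0$. The conditional law of $A_I$ is that of $B$ given $\Omega$. So we must study
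\[X=ZY=\sum_jz_jy_j^T\]
given $\Omega$. Under $\nu_0$, the $z_j$ are independent, centered, bounded by $\sqrt K$, and have covariance $v_j\Id$.

By \eqref{eq:colsums}, at most $\eta n$ indices have $|c_j/K-p|>\eta$. So $\nu_0$ is admissible and $\bar v=n^{-1}\sum_jv_j\ge c$. The vector $S$ is a fixed invertible linear function of $Z\one/\sqrt n$. Along any subsequence on which $\bar v$ converges, $S$ thus has a nondegenerate centered Gaussian limit. By \eqref{eq:Omega}, Lemma~\ref{lem:low} and dominated convergence, $n^{r/2}\nu_0(\Omega)$ tends to the density of this limit at $0$. Hence $\nu_0(\Omega)\ge c_Kn^{-r/2}$.

\smallskip\noindent\textbf{Tilting: }Fix an $r\times r$ matrix $\Lambda$, and let $\nu_\Lambda$ be the probability measure proportional to $e^{\ang{\Lambda,X}}\nu_0$. Its columns are independent, and the density of the $j$th one with respect to its old law is $\exp(O_{K,\Lambda}(|y_j|))$. As $\sum_j|y_j|^2=r$, this density lies in $[e^{-\eta},e^\eta]$ for all but $O_{K,\Lambda}(1)$ indices. So $\nu_\Lambda$ is admissible. Also $\E_0e^{\ang{\Lambda,X}}\le C_{K,\Lambda}$ by Hoeffding's lemma.

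For $u\in\Sp^{r-1}$, define a finite measure on $r\times r$ matrices by
\[\mu_{u,w}(f)=w^{-r}\,\E_0\big[f(X)e^{-|Xu|^2/2w^2}\mid\Omega\big].\]
The vector $Yu$ is smooth. By Lemma~\ref{lem:low}, for $w\in[w_0,1]$ we get
\begin{equation}\label{eq:tilt}
\mu_{u,w}(e^{\ang{\Lambda,\cdot}})=\frac{\E_0e^{\ang{\Lambda,X}}}{\nu_0(\Omega)}\,F_{\nu_\Lambda}(Yu,w)\le C_{K,\Lambda}.
\end{equation}
In particular, every moment of $\mu_{u,w}$ is bounded uniformly in $u$ and $w$.

\smallskip\noindent\textbf{Integrating over the sphere: }Let $R_w(X)=w^{1-r}\int_{\Sp^{r-1}}e^{-|Xu|^2/2w^2}\,du$, where $du$ is surface measure. Then
\begin{equation}\label{eq:rice}
w^{-1}\E_0[f(X)R_w(X)\mid\Omega]=\int_{\Sp^{r-1}}\mu_{u,w}(f)\,du.
\end{equation}
A unit vector $u$ within $w/(1+\norm X)$ of a least singular vector of $X$ has $|Xu|^2\le s_r(X)^2+w^2$. So for $w\le1$,
\begin{equation}\label{eq:cap}
e^{-s_r(X)^2/2w^2}\le C_K(1+\norm X)^rR_w(X).
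\end{equation}
Together, \eqref{eq:tilt}--\eqref{eq:cap} prove (a), which is trivial for $w>1$.

\smallskip\noindent\textbf{The Gaussian limit: }To prove (b), consider any sequence of data as in its statement, with $n\to\infty$. Passing to a subsequence, we may assume that $p$ converges, that $w$ converges in $[0,\infty]$, and that the matrix
\[\Sigma=\sum_jv_j(y_j,n^{-1/2})(y_j,n^{-1/2})^T\]
converges. As $Q$ is the Schur complement of the entry $\bar v$ in $\Sigma$, it has a limit $Q_*$. Let $X_*=GQ_*^{1/2}$, where $G$ is standard Gaussian. The ratio $s_r(X_*)/s_r(G)$ lies between $\alpha\lim\sigma$ and $\beta\lim\sigma$, and $\Psi_r$ is concave. So it suffices to prove that
\begin{equation}\label{eq:ratio}
\nu_0[s_r(X)\le w\mid\Omega]=(1+o(1))\PP[s_r(X_*)\le w].
\end{equation}

Under $\nu_0$, the rows of $(X,Z\one/\sqrt n)$ are uncorrelated and each has covariance $\Sigma$. Since $\max_j|y_j|\to0$, the pair $(X,S)$ has a Gaussian limit. In the limit, the first component conditioned on the second being zero has the law of $X_*$. Fix $u$ and $\Lambda$, and put
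\[\chi(\theta)=\E_0\big[e^{\ang{\Lambda,X}+i\theta\cdot Xu}\mid\Omega\big]=\frac{\int\E_0e^{\ang{\Lambda,X}+i\theta\cdot Xu+i\phi\cdot S}\,d\phi}{\int\E_0e^{i\phi\cdot S}\,d\phi},\]
with integrals over the cube in \eqref{eq:Omega}. The integrands converge pointwise, because $X$ has bounded exponential moments. Lemma~\ref{lem:low}, applied to $\nu_\Lambda$ and $\nu_0$, dominates them. We conclude that
\begin{equation}\label{eq:chi}
\chi(\theta)\to\chi_*(\theta):=\E e^{\ang{\Lambda,X_*}+i\theta\cdot X_*u},\qquad|\chi(\theta)|\le C_{K,\Lambda}e^{-c_K|\theta|^2}\quad\text{for }|\theta|\le\delta\sqrt n/4.
\end{equation}
Taking $\theta=0$ shows that $X$ given $\Omega$ converges in law to $X_*$. As $s_r(X_*)$ has no atoms, this proves \eqref{eq:ratio} unless $w\to0$.

\smallskip\noindent\textbf{Small scales: }Suppose that $w\to0$. In this step we use only that $w\ge w_0$. By Fourier inversion,
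\[\mu_{u,w}(e^{\ang{\Lambda,\cdot}})=(2\pi)^{-r/2}\int e^{-w^2|\theta|^2/2}\chi(\theta)\,d\theta.\]
Since $Yu$ is smooth, the region $|\theta|>\delta\sqrt n/4$ contributes $O_{K,\Lambda}(n^{r/2-K})$. By \eqref{eq:chi}, the whole expression tends to $(2\pi)^{-r/2}\int\chi_*$. This is the Laplace transform at $\Lambda$ of the measure
\[\mu_u=(u^TQ_*u)^{-r/2}\cdot\operatorname{Law}(X_*\mid X_*u=0).\]
As $\Lambda$ is arbitrary, $\mu_{u,w}(f)\to\mu_u(f)$ for every continuous $f$ of polynomial growth. By \eqref{eq:tilt}, we may integrate this limit over $u$.

Each $\mu_u$ is carried by matrices of rank $r-1$, which lie in the open set $\mc O=\{s_{r-1}>s_r\}$. Let $\psi$ be a continuous function with values in $[0,1]$ and compact support in $\mc O$. Apply Laplace's method at the two least singular vectors of $X$. Uniformly on the support of $\psi$, it gives
\[e^{-s_r(X)^2/2w^2}=(1+o(1))D(X)R_w(X),\qquad D(X)=\frac12\prod_{i<r}\Big(\frac{s_i(X)^2-s_r(X)^2}{2\pi}\Big)^{1/2}.\]
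So by \eqref{eq:rice}, $w^{-1}\E_0[\psi(X)e^{-s_r(X)^2/2w^2}\mid\Omega]\to\int\mu_u(\psi D)\,du$. By \eqref{eq:cap}, the same expression with $1-\psi$ in place of $\psi$ has upper limit at most $C_K\int\mu_u((1-\psi)(1+\norm\cdot)^r)\,du$. This bound tends to zero as $\psi$ increases to $\one_{\mc O}$. Therefore
\begin{equation}\label{eq:laplace}
w^{-1}\E_0\big[e^{-s_r(X)^2/2w^2}\mid\Omega\big]\to\kappa_*:=\int_{\Sp^{r-1}}\mu_u(D)\,du\in(0,\infty).
\end{equation}

Since $w\ge nw_0$, we may apply \eqref{eq:laplace} with any fixed multiple of $w$. Thus $w^{-1}$ times the conditional law of $s_r(X)^2/w^2$ has Laplace transform tending to $\kappa_*/\sqrt{2z}$ at each $z>0$. By the continuity theorem for Laplace transforms of measures \cite[Section~XIII.1]{Fel}, the distribution functions converge, and so
\[w^{-1}\nu_0[s_r(X)\le w\mid\Omega]\to\kappa_*\sqrt{2/\pi}.\]
The same argument applies to $X_*$ itself, because $\chi_*$ has Gaussian decay on all of $\R^r$, uniformly in $u$. It gives the same limit, which proves \eqref{eq:ratio}.
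\end{proof}

\subsection{Delocalization}
To apply Proposition~\ref{prop:block}(b), we need the $y_j$ to be small. It is important that the dependence on $K$ below is polynomial.

\begin{lemma}[Delocalization of the kernel]\label{lem:deloc}
For $|I|=K\ge K_0$, we have $\E\big[\one_{\mc E}\,n\sum_j|y_j|^4\big]\le CK^6$.
\end{lemma}
\begin{proof}
Let $m$ be even with $2K+2\le m\le\sqrt n$, and let $T$ be a set of $m$ columns. The vectors in $\R_0^n$ that vanish on $I$ and are orthogonal to all columns outside $T$ form a space of dimension at least $m-K-1\ge m/2$. Choose a subspace of dimension $m/2$, depending only on the columns outside $T$, and let $P$ be the orthogonal projection onto it. We claim that on $\mc E$, except with probability $4m^2e^{-cm}$,
\begin{equation}\label{eq:columns}
c\sqrt m\le|PA^{(j)}|\le2\sqrt m\qquad\text{for all }j\in T.
\end{equation}

For distinct $j,k\in T$, let $\xi=A^{(j)}-A^{(k)}$, and let $t_{jk}$ be the sum of $P_{ii}$ over the support of $\xi$. Condition on all other columns. This fixes $P$, $t_{jk}$ and $A^{(j)}+A^{(k)}$, and $\xi$ is a uniform zero-sum sign vector on its support. If the support has size $q\ge2$, the covariance of $\xi$ on it is $\frac q{q-1}(\Id-J/q)$. Hence, conditionally,
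\[t_{jk}-1\le\E|P\xi|^2\le m,\qquad\E|PA^{(j)}|^2\ge\tfrac14\E|P\xi|^2.\]
Apply Theorem~\ref{thm:tools}(i) to both norms, recalling that $m\ge K_0$ is large. Except with probability $4m^2e^{-cm}$, every pair satisfies $|P\xi|\le2\sqrt m$, and also $|PA^{(j)}|\ge c\sqrt m$ if $t_{jk}\ge\lambda\delta^3m/4$. Since $\sum_{k\in T}PA^{(k)}=dP\one=0$, the upper bound in \eqref{eq:columns} follows by averaging over $k$.

For the lower bound, call a row \emph{balanced} if it has at least $\lambda m/2$ zeros and at least $\lambda m/2$ ones in $T$. On $\mc E$, all but $\delta n$ rows are balanced, by \eqref{eq:colsums}. By (E2), every unit vector in the range of $P$ is $\delta$-spread, so it has squared norm at least $\delta^3$ on the balanced rows. The sum of $P_{ii}$ over these rows is therefore at least $\delta^3m/2$. Averaging over $k$ shows that for each $j\in T$ there is $k\in T$ with $t_{jk}\ge\lambda\delta^3m/4$. This proves the claim.

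Now fix $j$, and take a unit vector $x\in V_I$ with $x_j=|y_j|$. As $\widetilde Ax$ is supported on $I$, we have $|\sum_{k\in T}x_kPA^{(k)}|=|PAx|\le\tau$. If $j\in T$ and \eqref{eq:columns} holds, then
\[|y_j|\le C\Big(\tau+\sum_{k\in T\setminus\{j\}}|y_k|\Big).\]
Choose $T$ uniformly among the $m$-sets containing $j$, independently of $A$. Since $\sum_k|y_k|^2=r$, for every $A$ the last sum is at most $2m\sqrt{K/n}$ with probability at least $1/2$. Therefore
\[\PP\big[\mc E,\ \sqrt n\,|y_j|>Cm\sqrt K\big]\le8m^2e^{-cm}.\]
For the largest permitted $m$ this event is empty, as $|y_j|\le1$. Summing over $m$ gives $\E[\one_{\mc E}n^2|y_j|^4]\le CK^6$.
\end{proof}

\begin{corollary}[Lower tail of the reduced matrix]\label{cor:block}
Let $\zeta>0$, and let $K$ be sufficiently large in terms of $\lambda,\eps,\zeta$. For large $n$, all $|I|=K$ and all $t\ge n^2w_0$,
\[\big|\PP[s_r(X_I)\le t\sigma/\sqrt K]-\Psi(t)\big|\le\zeta t.\]
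\end{corollary}
\begin{proof}
We first estimate $Q$ on $\mc G_I$. Always $v_j\le1$, and $v_j\ge\sigma^2/2$ for all but $\eta n$ indices. For unit $u$ and any $a\in\R$, the $\delta$-spread vector $Yu$ has at least $\delta n$ coordinates at distance at least $\delta/\sqrt n$ from $a$. Hence
\begin{equation}\label{eq:Qcrude}
(\sigma^2\delta^3/4)\Id\preceq Q\preceq\Id.
\end{equation}
Next, since $\sum_jy_j=0$,
\[Q-\sigma^2\Id=\sum_j(v_j-\sigma^2)y_jy_j^T-\omega\omega^T/\bar v,\qquad\omega=n^{-1/2}\sum_j(v_j-\sigma^2)y_j.\]
We have $|v_j-\sigma^2|\le|c_j/K-p|+1/K$. So $|\omega|^2\le C/K$, by \eqref{eq:colsums} and $\norm Y=1$. Letting $T=\{j:|c_j/K-p|>K^{-1/4}\}$, we obtain
\[\norm{Q-\sigma^2\Id}\le CK^{-1/4}+\sum_{j\in T}|y_j|^2.\]
Each $c_j$ is hypergeometric, so $\E|T|\le2ne^{-2\sqrt K}$ by Hoeffding's inequality. By Cauchy--Schwarz and Lemma~\ref{lem:deloc}, $\E[\one_{\mc E}\sum_{j\in T}|y_j|^2]\le CK^3e^{-\sqrt K}$. With \eqref{eq:good}, this shows that
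\begin{equation}\label{eq:Qfine}
\norm{Q-\sigma^2\Id}\le CK^{-1/4}
\end{equation}
except with probability $C/K$. Lemma~\ref{lem:deloc} also gives $\PP[\max_j|y_j|>n^{-1/8}]=o(1)$.

We now split $\PP[s_r(X_I)\le t\sigma/\sqrt K]$ according to the value of $A_{I^c}$, assigning each value to the first applicable case.
\begin{itemize}
\item The values for which $\mc G_I$ fails contribute at most $w_0=o(t)$.
\item Those with $\max_j|y_j|>n^{-1/8}$ contribute $o(t)$, by Proposition~\ref{prop:block}(a).
\item Those violating \eqref{eq:Qfine} contribute at most $Ct/K$. Here we use Proposition~\ref{prop:block}(b), \eqref{eq:Qcrude} and $\Psi_r(w)\le\sqrt r\,w$, so that $C$ is independent of $K$.
\item For the rest, Proposition~\ref{prop:block}(b) and the Lipschitz bound on $\Psi_r$ show that the conditional probability is $\Psi_r(t/\sqrt r)+O(K^{-1/4}t)$.
\end{itemize}
The last case has probability $1-O(1/K)$. Now apply \eqref{eq:edelman}.
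\end{proof}

\subsection{Sampling the inverse}
It remains to compare $\norm N$ with $\norm{NU_I}$. The error is governed by
\[\Gamma=\Big(\frac1n\sum_{i=1}^n|N^{(i)}|^4\Big)^{1/4}.\]

\begin{lemma}[Columns of the inverse]\label{lem:Gamma}
For all $v>0$, we have $\PP[\Gamma\ge v]\le C(1/v+w_0)$.
\end{lemma}
\begin{proof}
We may assume that $v\ge2$. By transposition, we may replace $\Gamma$ by $\Gamma'=(n^{-1}\sum_j|N_j|^4)^{1/4}$. Independently of $A$, choose a uniform set $I$ of size $K_0$ and a uniform ordered pair of distinct $i,i'\in I$. Put $x=N(e_i-e_{i'})\in V_I$.

Fix $A\in\mc E$ with $\Gamma'\ge v$. The rows with $|N_j|\ge1$ contribute at least $nv^4/2$ to $\sum_j|N_j|^4$. For such a row, $u=N^Te_j/|N_j|$ lies in $\Sp_0^{n-1}$ and satisfies $|A^Tu|\le1+\tau$. So $u$ is $\delta$-spread, and $|x_j|\ge\delta|N_j|/\sqrt n$ with probability at least $\delta^2$. Weight these rows by $|N_j|^4$. With probability at least $\delta^2/2$, the last inequality holds for at least a $\delta^2/2$ fraction of the total weight, and then $n\sum_jx_j^4\ge cv^4$.

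On the other hand, $|x_j|\le|y_j||x|\le\sqrt2\,|y_j|\norm{NU_I}$. Put $\Xi=(n\sum_j|y_j|^4)^{1/4}$, which is determined by $I$ and $A_{I^c}$. Using \eqref{eq:inverse}, we have shown that
\[\PP[\mc E,\ \Gamma'\ge v]\le C\,\PP\big[s_{K_0-1}(X_I)\le C\Xi/v+\tau\big].\]
By Proposition~\ref{prop:block}(a) and \eqref{eq:good}, the right side is at most $C(\E\Xi/v+w_0)$. Finally, $\E\Xi\le C$ by Lemma~\ref{lem:deloc}, \eqref{eq:good}, and the deterministic bound $\Xi^4\le K_0n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\eps$ may be taken arbitrarily small and $h\ge h(\lambda)$, it suffices to treat $t\ge e^{-(h-4\eps)n}$. Fix $\zeta>0$ and a large $K$ as in Corollary~\ref{cor:block}. Let $I$ be a uniform set of size $K$, independent of $A$, and put
\[a=\norm N/\sqrt n,\qquad b=\norm{NU_I}/\sqrt K.\]
With $\bar N=K^{-1}\sum_{i\in I}N^{(i)}$, we have
\[a^2=\Big\|\frac1n\sum_{i=1}^nN^{(i)}(N^{(i)})^T\Big\|,\qquad b^2=\Big\|\frac1K\sum_{i\in I}N^{(i)}(N^{(i)})^T-\bar N\bar N^T\Big\|.\]
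Sampling without replacement has no larger variance than sampling with replacement. So, given $A$, the two averages have mean squared Hilbert--Schmidt distance at most $\Gamma^4/K$. Likewise $\E_I|\bar N|^2\le\Gamma^2/K$, since $N\one=0$. Hence
\[\E_I(a-b)^2\le\E_I|a^2-b^2|\le2\Gamma^2/\sqrt K.\]
By Markov's inequality and Lemma~\ref{lem:Gamma}, for all $u>0$,
\[\PP[|a-b|>u]\le\E\min\Big(1,\frac{2\Gamma^2}{u^2\sqrt K}\Big)=\int_0^1\PP\big[\Gamma>uK^{1/4}\sqrt{z/2}\big]\,dz\le C\Big(\frac1{uK^{1/4}}+w_0\Big).\]
Take $u=K^{-1/8}/(t\sigma)$ and $t_\pm=(1\pm3K^{-1/8})t$. By \eqref{eq:inverse}, outside an event of probability $C(K^{-1/8}t+w_0)$,
\[s_r(X_I)\le\frac{t_-\sigma}{\sqrt K}\quad\Longrightarrow\quad s_n(A)\le\frac{t\sigma}{\sqrt n}\quad\Longrightarrow\quad s_r(X_I)\le\frac{t_+\sigma}{\sqrt K}.\]
Since $\Psi$ is $1$-Lipschitz, Corollary~\ref{cor:block} gives
\[\big|\PP[s_n(A)\le t\sigma/\sqrt n]-\Psi(t)\big|\le(2\zeta+CK^{-1/8})t+Cw_0.\]
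Here $C$ is independent of $K$, and $w_0\le e^{-\eps n}t$. As $\zeta$ and $1/K$ can be arbitrarily small, the left side is $o(t)$ uniformly in our range. This proves the theorem for $t\le t_0$, for any fixed $t_0$. For $t>t_0$, both the probability and $\Psi(t)$ lie in $[\Psi(t_0)-o(1),1]$ by monotonicity. Letting $t_0\to\infty$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Apply Theorem~\ref{thm:main} with $\eps/2$ in place of $\eps$ and with $t=\max\big(\kappa\sqrt n/\sigma,\binom nd^{-1+\eps/2}\big)$, and use $\Psi(t)\le t$. This gives the first claim. The second follows from the case $\kappa=0$ and Lemma~\ref{lem:compare}(ii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACW} R. Adamczak, D. Chafa\"i, and P. Wolff, \emph{Circular law for random matrices with exchangeable entries}, Random Structures Algorithms \textbf{48} (2016), 454--479.

\bibitem{Bol} E. Bolthausen, \emph{An estimate of the remainder in a combinatorial central limit theorem}, Z. Wahrsch. Verw. Gebiete \textbf{66} (1984), 379--386.

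\bibitem{CJMS} M. Campos, M. Jenssen, M. Michelen, and J. Sahasrabudhe, \emph{The least singular value of a random symmetric matrix}, Forum Math. Pi \textbf{12} (2024), e3.

\bibitem{CGM} E. R. Canfield, C. Greenhill, and B. D. McKay, \emph{Asymptotic enumeration of dense 0-1 matrices with specified line sums}, J. Combin. Theory Ser. A \textbf{115} (2008), 32--66.

\bibitem{Cook} N. A. Cook, \emph{On the singularity of adjacency matrices for random regular digraphs}, Probab. Theory Related Fields \textbf{167} (2017), 143--200.

\bibitem{Cook2} N. A. Cook, \emph{The circular law for random regular digraphs}, Ann. Inst. Henri Poincar\'e Probab. Stat. \textbf{55} (2019), 2111--2167.

\bibitem{Ede} A. Edelman, \emph{Eigenvalues and condition numbers of random matrices}, SIAM J. Matrix Anal. Appl. \textbf{9} (1988), 543--560.

\bibitem{Fel} W. Feller, \emph{An introduction to probability theory and its applications}, vol.~II, 2nd ed., Wiley, 1971.

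\bibitem{Gong} S. Gong, \emph{The Spielman--Teng bound with the optimal exponential rate}, arXiv:2612.05941.

\bibitem{HC} H. He and G. Cheng, \emph{The smallest singular value of a random sign matrix: the Spielman--Teng conjecture}, arXiv:2611.32090.

\bibitem{HH} Y. He and J. Huang, \emph{The oriented Kesten--McKay law for random regular digraphs}, arXiv:2609.05297.

\bibitem{HSW} X. Hu, Z. Song, and X. Wu, \emph{Sharp singularity asymptotics for discrete random matrices}, arXiv:2609.39463.

\bibitem{Huang} J. Huang, \emph{Invertibility of adjacency matrices for random $d$-regular graphs}, Duke Math. J. \textbf{170} (2021), 3977--4032.

\bibitem{JSS} V. Jain, A. Sah, and M. Sawhney, \emph{The smallest singular value of dense random regular digraphs}, arXiv:2008.04755.

\bibitem{JSS2} V. Jain, A. Sah, and M. Sawhney, \emph{Sharp invertibility of random Bernoulli matrices}, arXiv:2010.06553.

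\bibitem{Kle} D. J. Kleitman, \emph{On a lemma of Littlewood and Offord on the distributions of linear combinations of vectors}, Adv. Math. \textbf{5} (1970), 155--157.

\bibitem{LYY} H. Liang, K. Yu, and T. Yu, \emph{Large corank of dense random regular digraphs}, arXiv:2610.06788.

\bibitem{LLTTY17} A. E. Litvak, A. Lytova, K. Tikhomirov, N. Tomczak-Jaegermann, and P. Youssef, \emph{Adjacency matrices of random digraphs: singularity and anti-concentration}, J. Math. Anal. Appl. \textbf{445} (2017), 1447--1491.

\bibitem{LLTTY19} A. E. Litvak, A. Lytova, K. Tikhomirov, N. Tomczak-Jaegermann, and P. Youssef, \emph{The smallest singular value of a shifted $d$-regular random square matrix}, Probab. Theory Related Fields \textbf{173} (2019), 1301--1347.

\bibitem{Mes} A. M\'esz\'aros, \emph{The distribution of sandpile groups of random regular graphs}, Trans. Amer. Math. Soc. \textbf{373} (2020), 6529--6594.

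\bibitem{Rog} B. A. Rogozin, \emph{An estimate for concentration functions}, Theory Probab. Appl. \textbf{6} (1961), 94--97.

\bibitem{RV} M. Rudelson and R. Vershynin, \emph{The Littlewood--Offord problem and invertibility of random matrices}, Adv. Math. \textbf{218} (2008), 600--633.

\bibitem{SSS} A. Sah, J. Sahasrabudhe, and M. Sawhney, \emph{On the Spielman--Teng conjecture}, Geom. Funct. Anal. \textbf{35} (2025).

\bibitem{SWYY} Z. Song, H. Wang, S. Yin, and K. Yu, \emph{The singularity probability of dense random regular graphs}, arXiv:2610.09380.

\bibitem{TV} T. Tao and V. Vu, \emph{Random matrices: the distribution of the smallest singular values}, Geom. Funct. Anal. \textbf{20} (2010), 260--297.

\bibitem{Tik} K. Tikhomirov, \emph{Singularity of random Bernoulli matrices}, Ann. of Math. (2) \textbf{191} (2020), 593--634.

\end{thebibliography}

\end{document}
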